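\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\VMHS}{VMHS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathbf{d}}

\title{A nilpotent section conjecture over $\C$ and Kodaira fibrations}
\author{Claude}
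\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Hodge theoretic section conjecture holds at a finite nilpotent level, with real coefficients, for every Kodaira fibration, and more generally for every non-isotrivial smooth family of curves over a projective base. For all large $n$, algebraic sections correspond bijectively to conjugacy classes of splittings of the real $n$-step nilpotent fundamental group sequence that are compatible with Hodge theory. This is an analogue over complex function fields of Kim's conjecture. The proof rests on a vanishing theorem for Hodge classes with coefficients in the symmetric powers of a normal function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we ask how much of the fundamental group of a family of curves is needed to recognize its algebraic sections. We begin with the arithmetic background. For a projective curve of genus at least $2$ over a number field, Grothendieck's section conjecture \cite{Gro97} identifies rational points with conjugacy classes of splittings of the \'etale fundamental group sequence. Kim \cite{Kim09} replaced the geometric fundamental group by its $n$-step unipotent quotient and kept only the splittings which satisfy a condition from $p$-adic Hodge theory. These form the Selmer variety of depth $n$. Kim's conjecture \cite{BDCKW} predicts that for large $n$ the Selmer variety cuts out exactly the rational points among the $p$-adic ones.

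We work over $\C$. By a \emph{family of curves} we mean a smooth morphism $f\colon X\to B$ of smooth connected projective varieties whose fibers are connected curves of genus $g\geq2$. We write $X(B)$ for its set of algebraic sections. A non-isotrivial family of curves has $g\geq 3$ \cite{Kas68}, and it is called a \emph{Kodaira fibration} if $B$ is a curve.

Xu \cite{Xu24} proposed two section questions for such families. The first asks whether $X(B)$ is the set of conjugacy classes of splittings of
\begin{equation}\label{eq:top}
1\to\pi_1(X_b)\to\pi_1(X)\to\pi_1(B)\to1 .
\end{equation}
Lee and Serv\'an showed in the appendix to \cite{Xu24} that the answer is no. The second asks whether $X(B)$ is the set of tensor functors on variations of mixed Hodge structure which split $f^*$. Here Xu proved injectivity and left surjectivity open. We show that Hodge theory does produce algebraic sections, and that a very small part of it is enough.

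\textbf{Nilpotent version of the question}. Let $U_n$ be the real Malcev completion of the maximal $n$-step nilpotent quotient of $\pi_1(X_b)$. It is a finite dimensional nilpotent Lie group. Pushing out \eqref{eq:top} gives
\begin{equation}\label{eq:nil}
1\to U_n\to\Pi_n\to\pi_1(B)\to1 .
\end{equation}
A splitting of \eqref{eq:nil} defines a local system on $X$, which one thinks of as the space of paths in the fibers starting at the splitting. We call the splitting \emph{Selmer} if this local system carries a real variation of mixed Hodge structure of the kind that actual path spaces carry (Definition \ref{def:selmer}). Let $\Sel_n(X/B)$ be the set of $U_n$-conjugacy classes of Selmer splittings. Our main result is the following.

\begin{theorem}[see Section \ref{sec:surj}]\label{thm:main}
Let $f\colon X\to B$ be a Kodaira fibration, or any non-isotrivial family of curves. There is an integer $n_0$ such that for every $n\geq n_0$ the section map
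$$\sec_n\colon X(B)\to\Sel_n(X/B)$$
is a bijection of finite sets.
\end{theorem}

There is no hypothesis on the monodromy. The Selmer condition involves no lattice and no finite cover of $X$. Moreover the Selmer set itself consists of sections, with no need to intersect it with a set of local points. The proof does not use the geometric Mordell conjecture \cite{Man63}, and so it reproves the finiteness of $X(B)$ for these families by way of a section conjecture.

For Xu's question we obtain the following. Let $\VMHS(X)$ be the category of graded-polarizable $\Q$-variations of mixed Hodge structure on $X$ which admit a lattice. A \emph{section functor} is an exact tensor functor $F\colon\VMHS(X)\to\VMHS(B)$ such that $F\circ f^*$ is isomorphic to the identity as a tensor functor. The integral functors of \cite{Xu24} give such functors after tensoring with $\Q$.

\begin{corollary}[see Section \ref{sec:surj}]\label{cor:functor}
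Let $f$ be a non-isotrivial family of curves and $F$ a section functor. There is a unique $s\in X(B)$ such that $F(E)$ and $s^*E$ have isomorphic real local systems for every $E$ with unipotent monodromy on the fibers. In particular, $f$ has a section functor if and only if it has an algebraic section.
\end{corollary}

\textbf{Version for the family of Jacobians}. Let $V$ be the variation with fibers $H_1(X_b,\R)$. A section of $\Pic^1_{X/B}$ embeds $X$ in the family of Jacobians. The differential $u$ of this embedding, in real period coordinates, is a closed $V$-valued $1$-form on $X$. Such forms belong to a finite dimensional real affine space $\mc P$. Each $u\in\mc P$ defines an extension of $\R$ by $V$ on $X$, and we write $\mc L_n^u$ for its $n$-th symmetric power (see \S\ref{sub:jac}). The main content of Theorem \ref{thm:main} is a criterion for $u$ to come from a section of $f$.

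\begin{theorem}[see Section \ref{sec:surj}]\label{thm:jac}
Let $f$ be a non-isotrivial family of curves. For all sufficiently large $n$ and all $u\in\mc P$, the form $u$ comes from an algebraic section of $f$ if and only if $H^2(X,\mc L_n^u)$ contains a real Hodge class of degree one on the fibers. This section is unique.
\end{theorem}

\begin{remark}
For a product $C\times B$ all constant sections give the same splitting, so some hypothesis on $f$ is needed. The Selmer condition is needed too, since the infinitely many splittings of Lee and Serv\'an stay distinct in $\Pi_1$. Our proof does not make $n_0$ explicit and does not treat singular fibers. Corollary \ref{cor:functor} does not assert that $F\cong s^*$ as functors.
\end{remark}

\textbf{Earlier work}. The closest result that we know is Hain's $\ell$-adic unipotent section conjecture for generic pointed curves of genus at least $5$, together with its truncated forms \cite{Hai11}. Luo and Watanabe \cite{LW26} recently extended it to genus at least $3$ and to profinite sections. These arguments use the structure of the mapping class group and do not apply when $B$ is a curve. Xu's question has a positive answer for the universal curve of genus at least $3$, where both sets are empty \cite{Xu25}. Wang \cite{Wan26} proved a Hodge theoretic form of Mochizuki's theorem using the full pro-algebraic completion. Over $\R$, Wickelgren \cite{Wic14} proved a $2$-nilpotent section conjecture. Over number fields, the pro-$p$ section conjecture fails in general \cite{Hos10}. A proof of the profinite conjecture over $p$-adic fields has been announced in \cite{OAI26}. We use none of these results.

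\textbf{Strategy}. A Selmer splitting has a cycle class, as in \cite{EW09}, and this class maps to a Hodge class with coefficients in the logarithm variation $\mc L_n^u$ of \cite{BL94}. We must show that such classes cannot exist for all $n$ unless $u$ vanishes on a curve. On $\Sym V$, multiplication by $u$ and contraction with $u$ satisfy K\"ahler identities. These give a Bochner inequality of Akizuki--Nakano type relating three consecutive symmetric powers. We sum the inequalities with weights, as in a Carleman estimate \cite{AV65}. The Bochner inequality alone just fails to allow weights that decay fast enough. An uncertainty principle, which uses non-isotriviality, gives the missing margin. A spectral gap then lets us stop the sum at a finite depth.

\section{Selmer splittings and families of curves}

In this section we define the Selmer set and reduce its computation to a question about the family of Jacobians. The base $B$ has any dimension.

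\subsection{Preliminaries and formulation of the question}
Variations are graded-polarizable, and real unless we say otherwise. We use the following standard facts about a variation of mixed Hodge structure $E$ on a smooth projective variety \cite{Zuc79,SZ85,Sai90}. The groups $H^i(E)$ carry mixed Hodge structures, compatible with morphisms, pullbacks and long exact sequences. If $E$ has weights $\leq w$, then $H^i(E)$ has weights $\leq w+i$. The subspace $F^pH^i(E)$ consists of the classes of closed smooth forms lying in the $p$-th step of the total Hodge filtration. In particular, for $E$ on $X$, the invariants of the fiber group form a subvariation, which is pulled back from $B$. We use the same letter for a variation on $B$ and its pullback to $X$.

Put $\pi=\pi_1(X_b)$, let $J\subset\R[\pi]$ be the augmentation ideal, and let $A_n=\R[\pi]/J^{n+1}$. Then $U_n$ is the Zariski closure of the image of $\pi$ in $A_n^\times$. Given a splitting $\sigma$ of \eqref{eq:nil}, let $\gamma\in\Pi_n$, with image $\bar\gamma\in\pi_1(B)$, act on $A_n$ by
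\begin{equation}\label{eq:action}
a\mapsto\gamma\,a\,\sigma(\bar\gamma)^{-1}.
\end{equation}
This means conjugation by $\sigma(\bar\gamma)$ followed by left multiplication by $\gamma\sigma(\bar\gamma)^{-1}\in U_n$. We get a local system $\mc A_n^\sigma$ on $X$ with quotients $\mc A_k^\sigma$ for $k\leq n$. The coproduct of $\R[\pi]$ gives flat maps $\mc A^\sigma_{i+j}\to\mc A^\sigma_i\otimes\mc A^\sigma_j$ for $i+j\leq n$.

\begin{definition}\label{def:selmer}
The splitting $\sigma$ is \emph{Selmer} if $\mc A_n^\sigma$ underlies a variation of mixed Hodge structure such that $W_{-k}=J^k$, the induced structure on $J/J^2=V$ is the usual one, and the coproducts are morphisms.
\end{definition}

If $\sigma$ comes from a section $s$, the stalk of $\mc A_n^\sigma$ at $x$ is spanned by the paths from $s(f(x))$ to $x$ in the fiber, and one has the relative form of the canonical variation of \cite{HZ87}. The next proposition, applied to $F=s^*$, shows that $\sec_n$ is well defined.

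\begin{proposition}\label{prop:functor}
A section functor $F$ gives compatible Selmer splittings $\sigma$ for all $n$. If $E$ is unipotent on the fibers, then the real local system of $F(E)$ is the pullback of that of $E$ along $\sigma$, for $n$ large. For $F=s^*$ we get the splitting induced by $s$.
\end{proposition}
\begin{proof}
Let $G_B$ be the Tannaka group of $\VMHS(B)$, and $G_X$ that of the subcategory of $\VMHS(X)$ of objects unipotent on the fibers. The functor $f^*$ is fully faithful and its image is closed under subobjects, so $G_X\to G_B$ is surjective. Its kernel is the Zariski closure of $\pi$ (compare \cite{Xu25}). Indeed, a unipotent subgroup of an algebraic group is the stabilizer of a vector in some representation, and $\pi$-invariant vectors lie in subobjects pulled back from $B$.

This kernel is the full Malcev completion $U$ of $\pi$ over $\Q$. To see this, recall that the truncated group rings of $\pi_1(X_{f(x)},x)$ form variations of mixed Hodge structure on $X$ \cite{Hai87}. On these $U$ acts by conjugation, and $U$ has trivial center.

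The fiber functor at $x\in X_b$ and the composite of $F$ with the fiber functor at $b$ differ by a $U$-torsor, which is trivial. So $F$ is the pullback along a section $\sigma\colon G_B\to G_X$, and this splits \eqref{eq:nil} for every $n$. Formula \eqref{eq:action} makes the rational form of $A_n$ a representation of $G_X$, with equivariant coproducts. Thus $\mc A_n^\sigma$ is a variation. On each fiber, the extension class of $\mc A_1^\sigma$ is a bijective morphism of mixed Hodge structures $H_1(X_b)\to J/J^2$, so $J/J^2$ has the usual structure. Finally $J^k/J^{k+1}$ is a quotient of $V^{\otimes k}$, so $W_{-k}=J^k$.
\end{proof}

\begin{lemma}\label{lem:conj}
Two Selmer splittings $\sigma,\tau$ of \eqref{eq:nil} are conjugate if $\mc A_1^\sigma$ and $\mc A_1^\tau$ are isomorphic extensions of the local system $\R$ by $V$.
\end{lemma}
\begin{proof}
Let $E\subset\mathrm{Hom}(\mc A_n^\sigma,\mc A_n^\tau)$ be the subvariation of $\pi$-invariants. Its stalk is $A_n$, acting by right multiplication, and $W_{-k}E$ is $J^k$. The obstruction to lifting $1\in H^0(X,E/W_{-1})$ is a class in $H^1(X,W_{-1}E)$, which spans a Hodge substructure of weight $0$. By hypothesis it dies in $H^1(X,W_{-1}E/W_{-2}E)$. So it comes from $H^1(X,W_{-2}E)$, which has negative weights, and it vanishes.

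Write $\sigma=z\tau$ with $z(\gamma)\in U_n$, and let $\pi_1(B)$ act on $A_n$ by conjugation through $\tau$. We have found $a\in1+J$ with $z(\gamma)\gamma(a)=a$ for all $\gamma$. Let $J'\subset J$ be the span of the powers $\xi^k$ with $\xi\in\operatorname{Lie}U_n$ and $k\geq2$. By Poincar\'e--Birkhoff--Witt, $J=\operatorname{Lie}U_n\oplus J'$, compatibly with the filtrations. Induction on the filtration shows that $a$ factors uniquely as $ya'$ with $y\in U_n$ and $a'\in1+J'$. Since $\pi_1(B)$ preserves $J'$, uniqueness gives $z(\gamma)\gamma(y)=y$. That is, $\sigma=y\tau y^{-1}$.
\end{proof}

\subsection{Reduction to the family of Jacobians}\label{sub:jac}
Let $D$ be the flat connection on $V$ and on its tensor powers, and let $Q$ be the polarization. Let $\mc P$ be the set of forms
$$u=\theta+\bar\theta,\qquad\theta\in A^{1,0}(X,V^{-1,0}),\qquad Du=0,$$
whose restriction to each fiber represents the identity in $H^1(X_b,V_b)=\operatorname{End}V_b$. Closed $1$-forms of pure total Hodge type are harmonic. So two elements of $\mc P$ agree on the fibers, and their difference is the pullback of a harmonic form on $B$. Hence $\mc P$ is a finite dimensional affine space.

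For $u\in\mc P$ let $N$ be multiplication by $u$ on $\Sym V$-valued forms, and put
$$\mc L_n^u=\Big(\bigoplus_{k=0}^n\Sym^kV,\ D+N\Big).$$
With the direct sum Hodge filtration and real structure, this is a variation of mixed Hodge structure. Rescaling the summands identifies it with $\Sym^n\mc L_1^u$. A \emph{Hodge class} in $H^2(X,\mc L_n^u)$ is a real class in $F^1$. Its \emph{degree} is the integral over a fiber of its image in $H^2(X,\R)$. Define
$$S_n=\{u\in\mc P: H^2(X,\mc L_n^u)\text{ has a Hodge class of degree }1\}.$$
These sets decrease with $n$.

Let $\sigma$ be Selmer. The element $1$ has a unique real lift in $F^0\mc A_1^\sigma$. If we identify $J/J^2$ with $V$ with the appropriate sign, the derivative of this lift is a form $u_\sigma\in\mc P$, and $\mc A_1^\sigma\cong\mc L_1^{u_\sigma}$. The form $u_\sigma$ is the harmonic representative of the extension class, so it depends only on the conjugacy class of $\sigma$. For $s\in X(B)$ we write $u_s$. Since $s^*\mc A_1$ splits, $u_s$ is the unique element of $\mc P$ with $s^*u_s=0$.

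\begin{proposition}\label{prop:cycle}
If $\sigma$ is a Selmer splitting of depth $n\geq4$, then $u_\sigma\in S_{n-4}$.
\end{proposition}
\begin{proof}
The groups $H^q(\pi,A_k)$ are computed by the Fox complex $A_k\to A_k^{2g}\to A_k$. By \cite{Lab70,Qui68}, the graded ring $\operatorname{gr}_J\R[\pi]$ is the tensor algebra of $V_b$ modulo the symplectic form. Its Koszul complex
$$0\to\operatorname{gr}^{j-1}\to(\operatorname{gr}^j)^{2g}\to\operatorname{gr}^{j+1}\to0$$
is exact for $j\geq0$, and is the associated graded of the Fox complex. So in degrees $q=0,1$ every class has a representative with values in $J^k$. Hence $R^qf_*\mc A_k\to R^qf_*\mc A_{k-1}$ is zero for $q=0,1$. Also $R^2f_*\mc A_k=R^2f_*\R$.

Now compare the Leray spectral sequences for different $k$. The generator of $H^0(B,R^2f_*\mc A_k)$ is killed by $d_2$ for $k=n-1$, and then by $d_3$ for $k=n-2$. So the degree map on $H^2(X,\mc A_{n-2})$ is onto, and its kernel dies in $H^2(X,\mc A_{n-4})$. The image of $H^2(X,\mc A_{n-2})$ in $H^2(X,\mc A_{n-4})$ is therefore a mixed Hodge substructure mapping isomorphically to $H^2(X_b,\R)$. This gives a Hodge class of degree one. Push it forward along the iterated coproduct $\mc A_{n-4}\to\Sym^{n-4}\mc A_1\cong\mc L_{n-4}^{u_\sigma}$.
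\end{proof}

\section{The family of Jacobians and injectivity}\label{sec:inj}

From here to the end of Section \ref{sec:van}, $f$ is a Kodaira fibration and $u\in\mc P$ is fixed. In this section we study the locus where $u$ degenerates.

Write $\theta=\sum\theta_je_j$ in a local unitary frame of $V^{-1,0}$. The \emph{Betti form}
$$\beta=i\sum\theta_j\wedge\bar\theta_j$$
is a constant multiple of $Q(u\wedge u)$. It is closed, semipositive, and positive on the fibers. Locally $u$ is the derivative of a real section of $V$ whose image in $V_\C/F^0$ is holomorphic, so $u$ is real analytic. Let $X^\circ$ be the open set where $\beta>0$. Let $\mc T\subset V_\C$ be the complexified image of $u$, a subbundle of rank $4$ over $X^\circ$.

\begin{lemma}\label{lem:nondeg}
The set $X^\circ$ is non-empty, so its complement has measure zero. No non-zero flat section of $V_\C$ over a connected open subset of $X^\circ$ takes values in $\mc T$.
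\end{lemma}
\begin{proof}
If the first claim fails, put $w=0$. If the second fails, let $w\neq0$ be a real flat section with values in $\mc T$. In both cases we regard $w$ as a section over a disc $\Delta\subset B$ and put $w'=w^{-1,0}$. Then $\theta$ has rank at most one modulo $w'$ on an open set, and so on all of $f^{-1}(\Delta)$.

Take local coordinates $(z,\zeta)$ on $X$, with $z$ a coordinate on $\Delta$. On a fixed fiber, $\kappa=\theta(\partial_\zeta)$ is holomorphic and parametrizes the canonical curve. Let $\Phi\colon V^{0,-1}\to V^{-1,0}$ be the Higgs field in the direction $\partial_z$. The equation $Du=0$ gives $\partial_{\bar\zeta}\,\theta(\partial_z)=\Phi\bar\kappa$. Apply $\partial_{\bar\zeta}$ to $\theta(\partial_z)\wedge\kappa\equiv0$ and polarize. We get
$$\Phi\overline{\kappa(\zeta')}\wedge\kappa(\zeta)\equiv0\pmod{w'}\qquad\text{for all }\zeta,\zeta'.$$
The values of $\kappa$ span $V^{-1,0}$, and $g-1\geq2$. So $\Phi$ takes values in $\C w'$. As $Dw=0$, it follows that $w'$ and $\bar w'$ span a flat subbundle. Its orthogonal complement is a subvariation with zero Higgs field. The components of $\theta$ in a flat frame of this complement are closed holomorphic $1$-forms $\alpha_1,\dots,\alpha_r$ on $f^{-1}(\Delta)$, with $r\geq g-1$. They are independent on each fiber, and $\alpha_i\wedge\alpha_j=0$.

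We finish with the argument of Castelnuovo and de Franchis, in the tubular form of \cite{GST19}. Near a general point, the meromorphic functions $\phi_i=\alpha_i/\alpha_1$ and $\psi=\alpha_1/d\phi_2$ are functions of a primitive of $\alpha_1$. So they satisfy the same polynomial relations on all nearby fibers. Hence these fibers cover one fixed smooth curve $C$. The forms $\alpha_i=\phi_i\psi\,d\phi_2$ descend to $C$, so $C$ has genus at least $g-1\geq2$. By Riemann--Hurwitz, each of these fibers is $C$ or an \'etale double cover of $C$. Thus $f$ is isotrivial, a contradiction.
\end{proof}

\begin{proposition}\label{prop:inj}
There is at most one section $s$ with $s^*u=0$. Any irreducible curve in $X$ on which $u$ vanishes is the image of such a section.
\end{proposition}
\begin{proof}
By the Leray spectral sequence, $H^2(X,\R)$ is spanned by the class of a fiber, by $[\beta]$, and by the classes $Q(f^*\gamma\wedge u)$ with $\gamma\in H^1(B,V)$. A section with $s^*u=0$ pairs with these to give $1$, $0$ and $0$. So two such sections $s\neq s'$ are homologous, and $s\cdot s=s\cdot s'\geq0$. But $\beta\cdot s=0$ and $\beta^2>0$, so $s\cdot s<0$ by the Hodge index theorem. This proves the first claim.

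A curve on which $u$ vanishes is not a fiber. If it had degree at least two over $B$, it would give two distinct sections after a finite base change. This contradicts the first claim for the new Kodaira fibration.
\end{proof}

\begin{lemma}\label{lem:currents}
Suppose that $u$ vanishes on no compact curve in $X$. If $\Omega_j$ are closed $2$-forms with $u\wedge\Omega_j\to0$ as currents, then $\Omega_j\to0$ as currents.
\end{lemma}
\begin{proof}
The form $u$ is injective on the tangent planes of the fibers. So $X$ is covered by boxes with real analytic coordinates $(b_1,b_2,y_1,y_2)$, where the $b_i$ are coordinates on $B$ and the $dy_i$ are two components of $u$ in a real flat frame. Put $v_i=u(\partial/\partial b_i)$.

Let $\Sigma$ be the set of points lying on a germ of real surface on which $u$ vanishes. By analyticity, $\Sigma$ meets a box in the union of those plaques $\{y=\text{const}\}$ on which $v_1=v_2=0$. So $\Sigma$ is closed. Its plaques are complex curves, since their tangent planes are $\ker\theta$.

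We have $\beta^2>0$, the class $[\beta]$ pairs positively with K\"ahler classes, and by hypothesis $\beta\cdot C>0$ for every curve $C$. The Nakai criterion for real $(1,1)$-classes \cite{Buc99,Lam99} says that such a class is K\"ahler. So $\beta+i\partial\bar\partial\varphi>0$ for a smooth function $\varphi$. This function is strictly subharmonic on the plaques of $\Sigma$, so it has no maximum on $\Sigma$. Hence $\Sigma$ is empty. At every point, therefore, some derivative $\partial_b^\alpha v_i$ is non-zero.

In a box, $dy_i\wedge\Omega_j\to0$ shows that $\Omega_j-\tau_j\,dy_1\wedge dy_2\to0$ for suitable functions $\tau_j$. Then $d\Omega_j=0$ gives $\partial_{b_i}\tau_j\to0$, and $u\wedge\Omega_j\to0$ gives $v_i\tau_j\to0$. By the Leibniz rule $(\partial_b^\alpha v_i)\tau_j\to0$ for all $\alpha$. So $\tau_j\to0$.
\end{proof}

\section{Symmetric powers and uniform estimates}\label{sec:est}

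In this section we prove estimates for forms with values in $E_k=\Sym^kV_\C$ which are uniform in $k$. Fix K\"ahler forms on $B$ and $X$, the latter being $\omega$, with fibers of area one. We write $(\ ,\ )$ and $\|\ \|$ for the $L^2$ product and norm, and $\Lambda$ for the adjoint of $\omega\wedge$. Constants $C$ may depend on $f$, $u$ and the metrics, but never on $k$.

\subsection{K\"ahler identities}
For $v\in V_\C$ let $a(v)$ be the derivation of $\Sym V_\C$ with $a(v)w=\langle w,v\rangle$ for $w\in V_\C$. We scale the Hodge metric on each $E_k$ so that $a(v)$ is the adjoint of multiplication by $v$. Then
\begin{equation}\label{eq:fock}
|v\xi|^2=|a(v)\xi|^2+|v|^2|\xi|^2,\qquad\sum|a(v_i)\xi|^2=k|\xi|^2
\end{equation}
for $\xi\in E_k$ and a unitary basis $(v_i)$.

Write $D=D'+D''$, where $D'$ and $D''$ have total Hodge types $(1,0)$ and $(0,1)$. Deligne's K\"ahler identities \cite{Zuc79} are $[\Lambda,D']=iD''^*$ and $[\Lambda,D'']=-iD'^*$. They imply that $D'$ and $D''$ have the same Laplacian, which is half that of $D$, and that $\{D',D''^*\}=0$. Put
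$$\mc E(\eta)=\|D'\eta\|^2+\|D'^*\eta\|^2=\tfrac12\big(\|D\eta\|^2+\|D^*\eta\|^2\big).$$
We also write $D=\nabla+\Psi$, with $\nabla$ unitary and $\Psi$ self-adjoint. For $0$-forms, $\|D\xi\|^2=\|D'\xi\|^2+\|D''\xi\|^2=\|\nabla\xi\|^2+\|\Psi\xi\|^2$.

Besides $N=u\wedge$, consider
$$M=-i\sum\bar\theta_j\wedge a(e_j)+i\sum\theta_j\wedge a(\bar e_j).$$
Up to sign, $M$ is contraction with $u$ by means of $Q$. Since $Du=0$, both $N$ and $M$ anticommute with $D$. They have pure types $(0,0)$ and $(1,1)$, so they anticommute with $D'$ and $D''$. For a $(1,0)$-form $\alpha$ one has $[\Lambda,\alpha\wedge]=-i(\bar\alpha\wedge)^*$ and $[\Lambda,\bar\alpha\wedge]=i(\alpha\wedge)^*$. It follows that
$$[\Lambda,M]=N^*,\qquad[\Lambda,N]=-M^*,\qquad\{N,M\}=2\beta\wedge .$$
Set $D'^\sharp=iD''$, $D''^\sharp=-iD'$, $N^\sharp=M$ and $M^\sharp=-N$, and extend $\sharp$ antilinearly. For each of these operators $T$ we then have $T^*=[\Lambda,T^\sharp]$ and $T^{\sharp\sharp}=-T$.

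On $2$-forms we use the Hodge--Riemann form
$$h(\alpha,\alpha')=(\alpha,\alpha')-(\Lambda\alpha,\Lambda\alpha'),\qquad h(\alpha)=h(\alpha,\alpha).$$
It satisfies $|h(\alpha,\alpha')|\leq\|\alpha\|\|\alpha'\|$. On $1$-forms we put $\|\eta\|_\beta^2=(\Lambda(\beta\wedge\eta),\eta)\geq0$. The integrands of $h$ and $\|\ \|_\beta^2$, viewed as $4$-forms, do not depend on $\omega$: they are wedge products of $\alpha$ with $\bar\alpha'$, and of $\eta$ with $\bar\eta$ and $\beta$, up to constants depending on the form type.

\begin{lemma}\label{lem:h}
For a $2$-form $\alpha$, $1$-forms $\eta,\xi$ and $T$ as above,
\begin{gather}
h(\alpha,T\xi)=(\Lambda T^\sharp\alpha,\xi),\label{eq:h1}\\
h(D'\eta,D''\xi)=0,\qquad h(D'\eta,D'\xi)=h(D''\eta,D''\xi),\label{eq:h2}\\
h(N\eta,D'\xi)=h(iD''\eta,M\xi),\qquad h(N\eta,D''\xi)=h(-iD'\eta,M\xi),\label{eq:h3}\\
h(N\eta)=h(M\eta)+2\|\eta\|_\beta^2.\label{eq:h4}
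\end{gather}
Moreover $e(\eta):=h(D'\eta)$ is non-negative.
\end{lemma}
\begin{proof}
We have $(\alpha,T\xi)=(\Lambda T^\sharp\alpha-T^\sharp\Lambda\alpha,\xi)$ and $\Lambda T\xi=-(T^\sharp)^*\xi$. This gives \eqref{eq:h1} and the first part of \eqref{eq:h2}. Applying \eqref{eq:h1} twice gives
$$h(S\eta,T\xi)-h(T^\sharp\eta,S^\sharp\xi)=(\Lambda\{T^\sharp,S\}\eta,\xi),$$
which contains the other identities. By \eqref{eq:h1}, $e(\eta)$ is unchanged if we add a $D''$-exact form to $\eta$. So we may assume $D''^*\eta=0$. Then $\Lambda D'\eta=0$ and $e(\eta)=\|D'\eta\|^2$.
\end{proof}

\subsection{Estimates along the fibers}
We write $f_*$ for integration of forms over the fibers. For a smooth vertical vector field $Z$ let $L_Z=D\iota_Z+\iota_ZD$. The metric of $E_k$ is constant along the fibers, so $L_Z+L_Z^*$ is bounded independently of $k$. Constants may now depend on $Z$.

\begin{lemma}\label{lem:fiber}
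Let $\eta\in A^1(X,E_k)$. Let $\xi$ be the $0$-form with $f_*(\xi\omega)=0$ such that $\eta'=\eta-D\xi$ is coclosed on each fiber. Then
\begin{align}
\|\eta'\|+\|L_Z\eta'\|&\leq C\big(\|D\eta\|+\|f_*(\eta\wedge u)\|+\|f_*(\eta\wedge\omega)\|\big),\label{eq:fiber}\\
\|L_Z\eta\|+\|D\iota_Z\eta\|&\leq C\big(\|\eta\|+\mc E(\eta)^{1/2}\big).\label{eq:garding}
\end{align}
Here $\eta\wedge u$ takes values in $E_k\otimes V$.
\end{lemma}
\begin{proof}
The right side of \eqref{eq:fiber} is the same for $\eta'$ as for $\eta$. Over a disc in $B$, trivialize $f$ smoothly and $E_k$ flatly, and write $\eta'=\alpha+\phi_1db_1+\phi_2db_2$. On a given fiber we apply scalar elliptic estimates to the coordinates in a unitary basis of $E_k$, so the constants do not depend on $k$. Let $d$ be the differential along the fibers.

The form $\alpha$ is coclosed, $d\alpha$ is a component of $D\eta$, and $f_*(\eta\wedge u)$ records the harmonic part of $\alpha$. This bounds $\alpha$ in the Sobolev space $H^1$ of the fiber. Next, $d\phi_i-\partial_{b_i}\alpha$ is a component of $D\eta$, up to sign. Differentiating the equation $d{*}\alpha=0$ in $b$ shows that the exact part of $\partial_{b_i}\alpha$ has norm at most $C\|\alpha\|$. This bounds $d\phi_i$. The mean of $\phi_i$ is a component of $f_*(\eta\wedge\omega)$, up to an error bounded by $C\|\alpha\|$. Integrating over $B$ proves \eqref{eq:fiber}.

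Now put $\zeta=L_Z\xi$, so that $D\zeta=L_Z\eta-L_Z\eta'$. We have
$$|(L_Z\eta,D\zeta)|\leq|(\eta,DL_Z\zeta)|+C\|\eta\|\|D\zeta\|,\qquad(\eta,DL_Z\zeta)=(D^*\eta,\iota_ZD\zeta).$$
Thus $\|D\zeta\|\leq C(\|\eta\|+\|D^*\eta\|+\|L_Z\eta'\|)$. With \eqref{eq:fiber} this bounds $L_Z\eta$, and hence $D\iota_Z\eta=L_Z\eta-\iota_ZD\eta$.
\end{proof}

\subsection{A spectral gap}
We use Varj\'u's form of the Solovay--Kitaev theorem \cite[Theorem 6]{Var13}. Let $H$ be a compact connected semisimple Lie group and $\mu$ a probability measure on it. Put $\gap_r(\mu)=1-\max\|\rho(\mu)\|$, where $\rho$ runs over the non-trivial irreducible representations with highest weight of length at most $r$. Then there are $c,r_0>0$, depending only on $H$, such that
$$\gap_r(\mu)\geq c\,\gap_{r_0}(\mu)\,(\log r)^{-2}\qquad(r\geq r_0).$$
Put $\ell_k=\log^2(k+2)$.

\begin{lemma}\label{lem:gapB}
For $\xi\in A^0(B,V_\C^{\otimes k})$ we have $\dist(\xi,\ker D)\leq C\ell_k\|D\xi\|$.
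\end{lemma}
\begin{proof}
Global flat sections are killed by $\nabla$ and $\Psi$. So the subbundle $I_k$ which they span, and its orthogonal complement, are both stable under $\nabla$ and $\Psi$. For sections of $I_k$ the lemma is the Poincar\'e inequality. So assume that $\xi$ is pointwise orthogonal to $I_k$.

Let $H_b$ be the group of unitary automorphisms of $V_{\C,b}$ fixing all the $I_{k,b}$. Parallel transport by $\nabla$ identifies these groups for different $b$. The algebraic monodromy group has semisimple identity component \cite[4.2.9]{Del71}. Being reductive, it is the pointwise stabilizer of the $I_{k,b}$. It preserves their orthogonal complements, so it is stable under adjoints. Hence $H_b$ is a maximal compact subgroup of it, and $H_b^0$ is semisimple.

Consider the holonomies along piecewise smooth loops at $b$, where on each piece we use one of the unitary connections $\nabla$ and $\nabla+i\Psi$. They form a subgroup of $H_b$. A tensor fixed by this subgroup extends to a global section which is parallel for both connections, and hence flat. A compact group is determined by its invariant tensors, so the subgroup is dense.

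Choose finitely many such holonomies $g_i$, meeting every component of $H_b$, so that those in $H_b^0$ support a measure with $\gap_{r_0}>1/2$. The highest weights in $V^{\otimes k}$ have length at most $Ck$. Varj\'u's theorem, followed by averaging over the components, gives
$$|v|\leq C\ell_k\max_i|g_iv-v|\qquad\text{for all }v\perp I_{k,b}.$$
The same bound holds after a small perturbation of the $g_i$ inside the group.

Using a frame of $TB$ along each loop and the exponential map, move the loops in families $\gamma_{i,b'}$ based at the points $b'$ of a small disc $O$ around $b$. The maps $b'\mapsto\gamma_{i,b'}(t)$ are then embeddings with Jacobians bounded below. For the corresponding holonomies,
$$|g_i(b')\xi(b')-\xi(b')|\leq C\int_0^1\big(|\nabla\xi|+|\Psi\xi|\big)(\gamma_{i,b'}(t))\,dt.$$
Hence $\|\xi\|_{L^2(O)}\leq C\ell_k\|D\xi\|$. Finally $\big|d|\xi|\big|\leq|\nabla\xi|$, so the Poincar\'e inequality for $|\xi|$ extends this bound to $B$.
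\end{proof}

\begin{proposition}\label{prop:gap}
Every $\eta\in A^1(X,E_k)$ is within distance $C\ell_k\,\mc E(\eta)^{1/2}$ of its harmonic projection.
\end{proposition}
\begin{proof}
By the Hodge decomposition, it suffices to prove $\dist(\eta,\ker D)\leq C\ell_k\|D\eta\|$ for $0$-forms and for $1$-forms on $X$. On $B$ this holds for $0$-forms with values in $E_k$ or $E_k\otimes V$, by Lemma \ref{lem:gapB}. It also holds for $1$-forms on $B$, because the Laplacians on $2$-forms and on $0$-forms are conjugate.

A $0$-form $\eta$ on $X$ is within $C\|D\eta\|$ of its mean $f_*(\eta\omega)$, and $Df_*(\eta\omega)=f_*(D\eta\wedge\omega)$. This settles degree $0$.

Let $\eta$ be a $1$-form. Then $\|Df_*(\eta\wedge u)\|\leq C\|D\eta\|$, so $f_*(\eta\wedge u)$ is within $C\ell_k\|D\eta\|$ of a flat section $s_0$ of $E_k\otimes V$. Contracting $s_0$ with $u$ by means of $Q$ gives, up to sign, a closed form $\eta_0$ with $f_*(\eta_0\wedge u)=s_0$. Subtract $\eta_0$ from $\eta$. In the same way, $f_*(\eta\wedge\omega)$ is now within $C\ell_k\|D\eta\|$ of a closed $1$-form on $B$. Subtract its pullback, which does not change $f_*(\eta\wedge u)$. Then \eqref{eq:fiber} gives $\|\eta-D\xi\|\leq C\ell_k\|D\eta\|$.
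\end{proof}

\subsection{An uncertainty principle}
For $\eta\in A^1(X,E_k)$ put
$$q_k(\eta)=(k+4)\|\eta\|_\beta^2-h(N\eta).$$
We first bound the integrand from below. At a point of $X^\circ$ we may compute it in the metric $\beta$. Choose the frame so that $\theta=\theta_1e_1+\theta_2e_2$ and $\theta_2$ vanishes on the fiber. Then $\theta_1,\theta_2,\bar\theta_1,\bar\theta_2$ are orthonormal. By \eqref{eq:fock}, on $1$-forms,
$$|N\eta|^2+|N^*\eta|^2=3|\eta|^2+\sum_{v\in\{e_1,e_2,\bar e_1,\bar e_2\}}|a(v)\eta|^2 .$$
The integrand of $h(N\eta)$ is at most $|N\eta|^2$. Therefore
\begin{equation}\label{eq:q1}
q_k(\eta)\geq\|\eta\|_\beta^2+\int_{X^\circ}\sum_{v}|a(v)\eta|_\beta^2,
\end{equation}
where $v$ runs over a unitary basis of $\mc T^\perp$.

Let $\mc T_1\subset V_\C$ be the rank $2$ subbundle spanned by the values of $u$ on vertical vectors. It has basis $e_1,\bar e_1$. Suppose that $\eta$ is \emph{horizontal}, meaning that it vanishes on vertical vectors. Then the terms of $N\eta$ involving $e_2$ and $\bar e_2$ are multiples of $\theta_2\wedge\bar\theta_2$. They are isotropic for $h$ and $h$-orthogonal to the other terms. So we may drop them, and the same computation gives
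\begin{equation}\label{eq:q2}
q_k(\eta)\geq C^{-1}\int_X\sum_v|a(v)\eta|^2,
\end{equation}
where now $v$ runs over a unitary basis of $\mc T_1^\perp$. Here we used that $\beta$ is positive on the fibers, so that $\|\ \|_\beta$ and $\|\ \|$ have comparable integrands on horizontal forms.

\begin{proposition}\label{prop:gain}
For every $K>0$ there is $\delta\in(0,1]$ such that for all $k$ and all $\eta\in A^1(X,E_k)$,
$$q_k(\eta)\geq\delta(k+4)\big(\|\eta\|^2-K^{-1}\mc E(\eta)\big).$$
\end{proposition}
\begin{proof}
Otherwise there is a sequence $\eta_j\in A^1(X,E_{k_j})$ with $\|\eta_j\|=1$, $\mc E(\eta_j)\leq K$ and $q_{k_j}(\eta_j)=o(k_j+4)$. If $k_j$ is constant along a subsequence, Rellich's theorem and \eqref{eq:q1} give a non-zero limit with $\|\eta\|_\beta=0$. This is impossible since $\beta>0$ almost everywhere. So $k_j\to\infty$. We drop the index $j$.

\emph{Step 1: negligible sections.} Let $\xi\in A^0(X,E_k)$ be a bounded sequence. Call a local smooth section $v$ of $V_\C$ \emph{negligible} if $a(v)\xi$ has norm $o(\sqrt k)$ on compact subsets of the domain of $v$. By \eqref{eq:fock}, it is equivalent to ask this of $v\xi$. Negligible sections form a module over smooth functions. If all sections over an open set are negligible, then $\xi\to0$ in $L^2_{\rm loc}$ there, again by \eqref{eq:fock}.

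Let $Y$ be a real vector field for which $\nabla_Y\xi$ and $\Psi_Y\xi$ are bounded. We claim that if $v$ is negligible, then so is $w=D_Yv$. We may assume that $v$ has compact support. From $w\xi=D_Y(v\xi)-vD_Y\xi$ we get
$$\|w\xi\|^2=\big(v\xi,D_Y^*(w\xi)\big)-\big(D_Y\xi,\ w\,a(v)\xi+\langle w,v\rangle\xi\big).$$
The operator $D_Y^*=-\nabla_Y+\Psi_Y-\operatorname{div}Y$ is a derivation plus a bounded function, so $\|D_Y^*(w\xi)\|=O(\sqrt k)$. Both terms on the right are therefore $o(k)$, as claimed.

\emph{Step 2: the vertical part.} Take $\xi=\iota_Z\eta$ with $Z$ vertical. By \eqref{eq:garding}, $\nabla\xi$ and $\Psi\xi$ are bounded. By \eqref{eq:q1}, sections of $\mc T^\perp$ over $X^\circ$ are negligible. By Step 1, so are all their iterated derivatives.

These derivatives span $V_\C$ at each point $x\in X^\circ$. Indeed, $\mc T^\perp$ is also the orthogonal complement of $\mc T$ for $Q$. If the derivatives did not span, there would be a flat $w\neq0$ such that $Q(w,v)$ vanishes to infinite order at $x$ for all sections $v$ of $\mc T^\perp$. By analyticity $w$ would lie in $\mc T$ near $x$, contrary to Lemma \ref{lem:nondeg}.

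So $\xi\to0$ in $L^2_{\rm loc}(X^\circ)$. The functions $|\xi|$ are bounded in the Sobolev space $H^1(X)$, hence in $L^4$, and $X\setminus X^\circ$ has measure zero. Thus $\xi\to0$ in $L^2(X)$.

\emph{Step 3: the horizontal part.} Let $\eta^h$ be the orthogonal projection of $\eta$ to the horizontal forms. By Step 2, $\|\eta-\eta^h\|\to0$. Since $0\leq q_k\leq C(k+4)\|\ \|^2$, we get $q_k(\eta^h)=o(k)$. Take $\xi=\iota_Y\eta=\iota_Y\eta^h$, with $Y$ orthogonal to the fibers. By \eqref{eq:q2}, sections of $\mc T_1^\perp$ are negligible for $\xi$. For vertical $Z$ we have $\Psi_Z=0$, and $D_Z\xi=\iota_YL_Z\eta+\iota_{[Z,Y]}\eta$ is bounded by \eqref{eq:garding}. So the iterated vertical derivatives of sections of $\mc T_1^\perp$ are negligible.

These span $V_\C$ at every point of $X$. Otherwise, as in Step 2, a fixed non-zero vector would lie in $\mc T_1$ along an open subset of a fiber, and the canonical map of that fiber would be constant. So $\xi\to0$. Altogether $\eta\to0$, a contradiction.
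\end{proof}

\section{Hodge classes and a vanishing theorem}\label{sec:van}

This section proves the following theorem for a Kodaira fibration.

\begin{theorem}\label{thm:van}
Suppose that $u$ vanishes on no compact curve. If $c_0\in H^2(X,\R)$ is the image of a Hodge class in $H^2(X,\mc L_n^u)$ for every $n$, then $c_0=0$.
\end{theorem}

\subsection{The equations of a Hodge class}
Let $A^i_{p,q}$ be the space of $i$-forms with values in $E_{p+q+i}$ of total Hodge type $(-p,-q)$. The operator $N$ preserves $(p,q)$, the operator $D'$ lowers $p$ by one, and $D''$ lowers $q$ by one. For $m\geq0$ put
$$C^i_m=\bigoplus_{p+q=m,\ p,q\geq0}A^i_{p,q},\qquad\|\eta\|^2=\sum_{p+q=m}\binom mp\|\eta_{p,q}\|^2 .$$
We extend $h$, $e$, $\mc E$ and $\|\ \|_\beta^2$ to families $(\eta_{p,q})_{p+q=m}$ with the same binomial weights. The estimates of Section \ref{sec:est} then hold on $C^1_m$, with $k=m+1$. For $m\geq1$ define $\dd\colon C^i_m\to C^{i+1}_{m-1}$ by
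$$(\dd\eta)_{p,q}=D'\eta_{p+1,q}+D''\eta_{p,q+1}.$$
Then $\dd^2=0$ and $\dd N+N\dd=0$. For $\eta\in C^1_{m-1}$ and $p+q=m$ we have
$$(\dd^*\eta)_{p,q}=\tfrac pmD'^*\eta_{p-1,q}+\tfrac qmD''^*\eta_{p,q-1}.$$
Thus $\dd^*\eta=\Lambda\dd^\sharp\eta$, where
$$(\dd^\sharp\eta)_{p,q}=\tfrac pm\,iD''\eta_{p-1,q}-\tfrac qm\,iD'\eta_{p,q-1}.$$

\begin{lemma}\label{lem:binom}
For $m\geq1$, $\eta\in C^1_{m-1}$ and $\xi\in C^1_m$,
\begin{gather*}
h(\dd\xi)=e(\xi),\qquad h(\dd^\sharp\eta)=\tfrac{m+1}m\,e(\eta),\qquad h(\dd^\sharp\eta,M\xi)=h(N\eta,\dd\xi),\\
\mc E(\xi)\leq\|\dd\xi\|^2+2\|\dd^*\xi\|^2 .
\end{gather*}
For $\eta\in C^1_0$ we have $\mc E(\eta)=e(\eta)+\|\dd^*\eta\|^2$.
\end{lemma}
\begin{proof}
The first line follows from \eqref{eq:h2} and \eqref{eq:h3}, together with $\frac pm\binom mp=\binom{m-1}{p-1}$ and $\frac qm\binom mp=\binom{m-1}p$. In $\dd^*\dd+\frac{m+1}m\dd\dd^*$ the mixed terms cancel, because $\{D',D''^*\}=0$. What remains on $A^1_{p,q}$ is
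$$\tfrac pmD'^*D'+\tfrac{p+1}mD'D'^*+\tfrac qmD''^*D''+\tfrac{q+1}mD''D''^*,$$
which dominates the Laplacian of $D'$. For the last claim, $e(\eta)=\|D'\eta\|^2-\|D''^*\eta\|^2$ and $\|\dd^*\eta\|^2=\|D'^*\eta\|^2+\|D''^*\eta\|^2$.
\end{proof}

\begin{lemma}\label{lem:eqs}
Suppose that $c_0$ is the image of a Hodge class in $H^2(X,\mc L^u_{n+2})$. Then there are a closed $(1,1)$-form $\Omega$ representing $c_0$, and $\eta_m\in C^1_m$ for $0\leq m\leq n+1$, such that
\begin{equation}\label{eq:system}
N\Omega=iD''D'\eta_0,\qquad N\eta_m+\dd\eta_{m+1}=0\quad(0\leq m\leq n).
\end{equation}
For any $\xi_m\in C^0_m$ with $\xi_{n+2}=0$, these equations are preserved by
\begin{equation}\label{eq:gauge}
\Omega\mapsto\Omega+iD''D'\xi_0,\qquad\eta_m\mapsto\eta_m+N\xi_m+\dd\xi_{m+1}.
\end{equation}
\end{lemma}
\begin{proof}
The Hodge class has a closed representative $c'$ with components only in $p\leq-1$. It has another, $c''$, with components only in $q\leq-1$. Write $c'-c''=-i(D+N)\eta$. Absorbing the components of $\eta$ with $p<0$ into $c'$, and those with $q<0$ into $c''$, we may assume that $\eta$ has components only in $p,q\geq0$. The components of the equation with $p,q\geq0$ then give $N\eta_m+\dd\eta_{m+1}=0$. We also get $c'_{-2,0}=0$ and $c'_{-1,0}=-iD'\eta_0$. So the $E_0$-component of $c'$ is the closed $(1,1)$-form $\Omega=c'_{-1,-1}$. The $(-1,-1)$-component of $(D+N)c'=0$ is $N\Omega=iD''D'\eta_0$. The last claim follows from the anticommutation relations.
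\end{proof}

\subsection{The weighted estimate}
Let $\Omega_0$ be the harmonic representative of $c_0$.

\begin{proposition}\label{prop:carleman}
For every $t>0$ there is an $n$ with the following property. Any solution of \eqref{eq:system} with $[\Omega]=c_0$ can be changed by \eqref{eq:gauge} so that $e(\eta_0)\leq4t\|\Omega_0\|^2$.
\end{proposition}
\begin{proof}
We use a sequence $\epsilon_m\geq0$ and an integer $n\geq2$, both to be chosen in Step 4. The constants $C$ do not depend on these or on $t$. Define
\begin{equation}\label{eq:t}
t_0=2t,\qquad t_1=t,\qquad\frac{m+3}{m+2}\cdot\frac{t_{m+2}}{t_{m+1}}=1+\frac{2+\epsilon_m}{m+5}\quad(m\geq0).
\end{equation}
Put $w_0=1$, and for $m\geq1$ put $w_m=w_{m-1}/t_m$ and $R_m=m/t_m$. Solving the recursion gives
\begin{equation}\label{eq:R}
R_m=\frac{15\,m(m+1)}{t\,(m+4)(m+5)}\prod_{j=0}^{m-2}\Big(1+\frac{\epsilon_j}{j+7}\Big)^{-1}\leq\frac{15}t .
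\end{equation}

\emph{Step 1: the choice of representative.} By the $\partial\bar\partial$-lemma and \eqref{eq:gauge}, we may start from $\Omega=\Omega_0$. Choose $\xi_0,\dots,\xi_{n+1}$ to minimize
$$t_0\|D'\xi_0\|^2+\sum_{m=0}^nw_m\|\eta_m+N\xi_m+\dd\xi_{m+1}\|^2 .$$
This is a least squares problem for a first order operator with injective symbol, so it has a smooth solution. Apply \eqref{eq:gauge} and keep the notation $\Omega,\eta_m$. The Euler--Lagrange equations are
\begin{equation}\label{eq:EL}
t_0D'^*D'\xi_0+N^*\eta_0=0,\qquad N^*\eta_m+t_m\dd^*\eta_{m-1}=0\quad(1\leq m\leq n),\qquad\dd^*\eta_n=0 .
\end{equation}
Write $e_m=e(\eta_m)\geq0$. Write $x_m=w_m\|\eta_m\|^2$ for $m\leq n$, and $x_{n+1}=0$. By \eqref{eq:system} and Lemma \ref{lem:binom},
\begin{equation}\label{eq:em}
e_{m+1}=h(N\eta_m)\qquad(0\leq m\leq n).
\end{equation}
The operators $N$ and $N^*$ have norm at most $C\sqrt{m+1}$ on $C^1_m$. So \eqref{eq:system}, \eqref{eq:EL} and Lemma \ref{lem:binom} give
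\begin{equation}\label{eq:energy}
\mc E(\eta_0)\leq e_0+CR_1x_1,\qquad w_m\mc E(\eta_m)\leq C(R_mx_{m-1}+R_{m+1}x_{m+1})\quad(1\leq m\leq n).
\end{equation}

\emph{Step 2: the Bochner inequalities.} For $1\leq m\leq n$, equation \eqref{eq:EL} says that $\Lambda$ kills $M\eta_m+t_m\dd^\sharp\eta_{m-1}$. Hence $h$ is non-negative on this form. We have $h(M\eta_m)=e_{m+1}-2\|\eta_m\|_\beta^2$ by \eqref{eq:h4} and \eqref{eq:em}. The cross term is
$$h(\dd^\sharp\eta_{m-1},M\eta_m)=h(N\eta_{m-1},\dd\eta_m)=-e_m .$$
Therefore
\begin{equation}\label{eq:Im}
2\|\eta_m\|_\beta^2\leq e_{m+1}-2t_me_m+\tfrac{m+1}m\,t_m^2e_{m-1}.
\end{equation}
For $m=0$, equation \eqref{eq:EL} says that $\Lambda(M\eta_0+t_0\Omega)=t_0\Lambda\Omega_0$. So $h(M\eta_0+t_0\Omega)\geq-t_0^2\|\Lambda\Omega_0\|^2$. By \eqref{eq:h1} we have $h(\Omega)=h(\Omega_0)$ and
$$h(\Omega,M\eta_0)=-(\Lambda N\Omega,\eta_0)=-(i\Lambda D''D'\eta_0,\eta_0)=-e_0 .$$
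Hence
\begin{equation}\label{eq:I0}
2\|\eta_0\|_\beta^2\leq e_1-2t_0e_0+t_0^2\|\Omega_0\|^2 .
\end{equation}

\emph{Step 3: summation.} Add \eqref{eq:I0} and the inequalities \eqref{eq:Im} multiplied by $w_m$. On the right, $e_0$ has coefficient $2t_1-2t_0=-2t$. For $0\leq m\leq n-2$, the coefficient of $e_{m+1}$ is
$$w_m\Big(1-2+\frac{m+3}{m+2}\cdot\frac{t_{m+2}}{t_{m+1}}\Big)=w_m\frac{2+\epsilon_m}{m+5}.$$
The coefficient of $e_n$ is $-w_{n-1}$, and that of $e_{n+1}$ is $w_n$.

On the left, Proposition \ref{prop:gain} with $k=m+1$ gives
$$2\|\eta_m\|_\beta^2\geq\frac2{m+5}\,e_{m+1}+2\delta\big(\|\eta_m\|^2-K^{-1}\mc E(\eta_m)\big).$$
By \eqref{eq:R} and \eqref{eq:energy}, $\sum w_m\mc E(\eta_m)\leq e_0+Ct^{-1}\sum x_m$. We take $K=2\max(C,1)/t$. This fixes $\delta$ in terms of $t$ alone. Since all the $e_m$ are non-negative, we obtain
\begin{equation}\label{eq:sum}
te_0+\delta\sum_{m=0}^nx_m\leq4t^2\|\Omega_0\|^2+\sum_{m=0}^{n-2}\frac{\epsilon_m}{m+5}\,w_me_{m+1}+w_ne_{n+1}.
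\end{equation}

\emph{Step 4: absorbing the remaining terms.} We have two bounds for $e_{m+1}$. The first is immediate from \eqref{eq:em}:
\begin{equation}\label{eq:b1}
w_me_{m+1}\leq C(m+5)x_m .
\end{equation}
For the second, let $\eta_m^H$ be the harmonic projection of $\eta_m$. The components of $N\eta_m^H$ are killed by $D'$ and $D''$, and $N\eta_m=-\dd\eta_{m+1}$. So $h(N\eta_m^H,N\eta_m)=0$ by \eqref{eq:h1}, and therefore $e_{m+1}=h(N(\eta_m-\eta_m^H),N\eta_m)$. Proposition \ref{prop:gap} and \eqref{eq:energy} now give, for $1\leq m\leq n$,
\begin{equation}\label{eq:b2}
w_me_{m+1}\leq C(m+5)\,\ell_{m+1}\sqrt{R_m+R_{m+1}}\;(x_{m-1}+x_m+x_{m+1}).
\end{equation}

We take $\epsilon_m=\epsilon$ for $m<m_1$ and $\epsilon_m=3$ for $m\geq m_1$, and make the choices in the following order.

First choose $\epsilon\in(0,1)$ small. By \eqref{eq:b1}, the terms with $m<m_1$ on the right of \eqref{eq:sum} then total at most $\frac\delta3\sum x_m$, whatever $m_1$ is.

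Next, \eqref{eq:R} gives $R_m\leq C't^{-1}m^{-\epsilon}$, with $C'$ independent of $m_1$. So $\ell_{m+1}\sqrt{R_m+R_{m+1}}\to0$, uniformly in $m_1$. By \eqref{eq:b2}, we can choose $m_1$ so that the terms with $m_1\leq m\leq n-2$ total at most $\frac\delta3\sum x_m$, whatever $n$ is.

Now $R_n=O(n^{-3})$ by \eqref{eq:R}, so $n\,\ell_{n+1}\sqrt{R_n+R_{n+1}}\to0$. By \eqref{eq:b2}, we can choose $n$ so that $w_ne_{n+1}\leq\frac\delta3\sum x_m$.

What remains of \eqref{eq:sum} is $te_0\leq4t^2\|\Omega_0\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:van}]
By Lemma \ref{lem:eqs} and Proposition \ref{prop:carleman}, there are closed forms $\Omega_j$ representing $c_0$ with $u\wedge\Omega_j=iD''D'\phi_j$ and $e(\phi_j)\to0$. Let $\phi\in A^1(X,V_\C)$ be a test form. By \eqref{eq:h1} and the Cauchy--Schwarz inequality for $e$,
$$|(\Lambda(u\wedge\Omega_j),\phi)|=|h(D'\phi_j,D'\phi)|\leq e(\phi_j)^{1/2}e(\phi)^{1/2}\to0 .$$
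The operator $\Lambda$ is an isomorphism from $3$-forms to $1$-forms, so $u\wedge\Omega_j\to0$ as currents. By Lemma \ref{lem:currents}, $\Omega_j\to0$ as currents. Hence $c_0=0$.
\end{proof}

\section{Surjectivity and finite depth}\label{sec:surj}

We return to a non-isotrivial family over a base of any dimension. We first identify the intersection of the sets $S_n$, and then show that they stabilize.

\begin{proposition}\label{prop:infinite}
The map $s\mapsto u_s$ is a bijection from $X(B)$ to $\bigcap_nS_n$.
\end{proposition}
\begin{proof}
It lands in $\bigcap S_n$ by Propositions \ref{prop:functor} and \ref{prop:cycle}. Let $u\in\bigcap S_n$. We must show that $s^*u=0$ for exactly one $s\in X(B)$.

Suppose that $B$ is a curve. The images in $H^2(X,\R)$ of the spaces of Hodge classes in $H^2(X,\mc L^u_n)$ form a decreasing sequence of subspaces. It stabilizes, so one class of degree one lies in all of them. By Theorem \ref{thm:van}, $u$ vanishes on a compact curve. Proposition \ref{prop:inj} finishes this case.

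If $\dim B=d>1$, take a general linear projection $B\dashrightarrow\mathbb P^{d-1}$. For $y$ in a dense open set $Y\subset\mathbb P^{d-1}$, the closure $B_y$ of the fiber is a smooth curve and $\pi_1(B_y)\to\pi_1(B)$ is onto. By the Torelli theorem, a family of curves is non-isotrivial exactly when $V$ has infinite monodromy. So the family over $B_y$ is a Kodaira fibration, and it has a unique section $s_y$ with $s_y^*u=0$. This proves uniqueness.

The sections over the curves $B_y$ are parametrized by a scheme over $Y$ with countably many components of finite type. The form $s^*u$ is harmonic, so it vanishes when its class does, and this is an open and closed condition. The union of the components where it holds maps bijectively to $Y$. So one of them is birational to $Y$, and the $s_y$ glue to a rational section $s$ of $f$. This is a morphism, because $B$ is smooth and the fibers of $f$ contain no rational curves. Finally $H^1(B,V)\to H^1(B_y,V)$ is injective, so $s^*u=0$.
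\end{proof}

\begin{lemma}\label{lem:constructible}
Each $S_n$ is a Boolean combination of real algebraic subsets of $\mc P$.
\end{lemma}
\begin{proof}
Let $\mc H$ be the finite dimensional space of $D$-harmonic forms with values in $\bigoplus_{k\leq n}E_k$. Let $P$ be the harmonic projection, $G$ the Green operator of the Laplacian of $D''$, and $\Gamma=D''^*G$. Then $D\Gamma+\Gamma D=1-P$, and $\Gamma$ preserves the Hodge filtration. The operator $N$ also preserves it, raises $k$, and is affine in $u$. Put
$$i_u=(1+\Gamma N)^{-1}|_{\mc H},\qquad p_u=P(1+N\Gamma)^{-1},\qquad d_u=PNi_u .$$
These are polynomial in $u$. By the homological perturbation lemma \cite{Cra04}, $i_u$ and $p_u$ are inverse filtered homotopy equivalences between $(\mc H,d_u)$ and the de Rham complex of $\mc L_n^u$. So $u\in S_n$ if and only if there are $\alpha\in F^1\mc H^2$ and $\gamma\in\mc H^1$ such that
$$d_u\alpha=0,\qquad\alpha-p_u\overline{i_u\alpha}=d_u\gamma,$$
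and the $E_0$-component of $\alpha$ has degree one. This is a finite system of real linear equations whose coefficients are polynomial in $u$. Its solvability is a condition on the ranks of two matrices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jac}]
The form $u_s$ depends only on the homotopy class of $s$. So $\bigcap S_n$ is countable, by Proposition \ref{prop:infinite}. The Zariski closures of the $S_n$ in $\mc P$ stabilize to a real algebraic set $S$. By Lemma \ref{lem:constructible}, for large $n$ the set $S_n$ contains a Zariski dense, Zariski open subset of $S$.

Suppose that $\dim S>0$. Choose a manifold of dimension $\dim S$ which is open in $S$. Each $S_n$ contains a dense open subset of it. By Baire's theorem $\bigcap S_n$ is uncountable, a contradiction. So $S$ is finite and $S_n=S$ for large $n$. Proposition \ref{prop:infinite} now proves the theorem, and shows that $X(B)$ is finite.
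\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n_0\geq4$ so that $S_n=S$ for $n\geq n_0-4$. Let $\sigma$ be a Selmer splitting of depth $n\geq n_0$. By Proposition \ref{prop:cycle}, $u_\sigma\in S$. So $u_\sigma=u_s$ for some $s\in X(B)$, and by Lemma \ref{lem:conj} the splitting $\sigma$ is conjugate to the one induced by $s$. Thus $\sec_n$ is surjective. It is injective because $u_s$ determines $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:functor}]
Let $\sigma$ be the compatible system of splittings given by Proposition \ref{prop:functor}. By Theorem \ref{thm:main}, in every large depth it is conjugate to the splitting of the section $s$ with $u_s=u_\sigma$. Hence $F(E)$ and $s^*E$ have isomorphic real local systems whenever $E$ is unipotent on the fibers.

Suppose that $s'$ has the same property, and take $E$ to be the rational form of $\mc A_1^\sigma$. The real local system of $F(E)$ is $\R\oplus V$, which is semisimple. So the extension $s'^*E$ splits and $s'^*u_\sigma=0$. Therefore $s'=s$.
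\end{proof}

\end{document}
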